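\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Order-one instability of linearly stable plasmas under\\ smooth perturbations in the 3-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Homogeneous equilibria that satisfy the Penrose condition are stable under small analytic or Gevrey perturbations, both for the Vlasov-Poisson system (VP) and for its version with massless electrons (VPME). In Sobolev spaces, plasma echoes obstruct the proof, but the solutions known to exhibit them stay close to the equilibrium. We show that stability itself fails. On the 3-dimensional torus, every sufficiently regular equilibrium that is not radially nonincreasing has perturbations, arbitrarily small in any prescribed weighted Sobolev norm, whose electric field grows to a fixed size. This applies to every anisotropic Maxwellian. Nonlinear stability under smooth perturbations is therefore decided by Gardner's monotonicity criterion, and not by linear stability.
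\end{abstract}

\section{Introduction}

This article concerns the long-time behaviour of a collisionless plasma near equilibrium. The distribution $f(t,x,v)$ of one species of particles, with $(x,v)\in\TT^3\times\RR^3$, evolves by
\begin{equation}\label{eq:V}
\pt_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla U,\qquad \rho=\int f\,dv,\qquad \int\rho\,dx=1 .
\end{equation}
For electrons in a fixed background, and for ions surrounded by thermalised electrons, the potential is given respectively by
\begin{equation}\label{eq:P}
(VP):\quad\Delta U=1-\rho,\qquad\qquad (VPME):\quad \Delta U=e^U-\rho .
\end{equation}
Both systems are globally well posed: see \cite{Loeper,Pallard} for VP, and the work of Griffin-Pickering and Iacobelli \cite{GPI} for VPME. The Wasserstein stability estimates behind these results deteriorate with time. Every probability density $\mu(v)$ is a steady state, and it is natural to ask which of these states are stable uniformly in time.

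There are two classical criteria. The Penrose condition \cite{Penrose} governs the linearised equation, and a growing linear mode leads to nonlinear instability \cite{GS,HKN}. Gardner's criterion \cite{Gardner} requires $\mu$ to be a nonincreasing function of $|v-v_0|$ for some $v_0$. It gives nonlinear stability through the conservation laws \cite{MP,Rein}. Many equilibria satisfy the first criterion and not the second. The simplest are the Maxwellians whose temperature depends on the direction.

\paragraph{Stability under smooth perturbations.}
Mouhot and Villani \cite{MV} proved Landau damping, and hence stability, for small analytic perturbations of Penrose stable equilibria. The theory now reaches the Gevrey-3 class \cite{BMM,GNR,IPWW}, and it has been extended to VPME \cite{GI,BCGIR}. At very low regularity there are small undamped waves near each equilibrium \cite{LZ}, and the Penrose condition is not open \cite{HM}. In between, the obstruction is the plasma echo \cite{GOM}. Bedrossian \cite{Bedrossian} constructed Sobolev-small solutions with arbitrarily long chains of echoes; see also \cite{Zillinger}. Luo \cite{Luo} recently constructed a solution with infinitely many cascades, for which a high Sobolev norm of the profile diverges.

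In these echo constructions the electric field stays small. They leave open whether a small smooth perturbation of a Penrose stable equilibrium must remain small, even in a weak norm. We prove that it need not, for every regular equilibrium outside Gardner's class.

The mechanism is a cycle. A wave that undergoes Landau damping can leave behind more phase-mixed structure than it brought in. A very small perturbation then refocuses this structure, and the process repeats. Related ideas occur in the physics literature, in the negative energy modes of Morrison and Pfirsch \cite{MPf} and in the recycling of transient growth proposed for shear flows in \cite{TTRD}.

Section~\ref{sec:cycle} shows that an ideal cycle is unstable. Sections~\ref{sec:optics} and~\ref{sec:approx} build approximate solutions that perform the refocusing, starting from smooth data. Section~\ref{sec:exact} turns them into exact solutions and concludes the proof.

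\section{Results and Outline}

\subsection{Main Result}

We take $\TT^3=(\RR/2\pi\ZZ)^3$ with normalised measure, and set
\[
\|f\|_{s,m}=\sum_{|\alpha|\le s}\sup_{x,v}\la v\ra^m|\pt^\alpha_{x,v}f| .
\]
We call a probability density $\mu(v)$ a \emph{regular equilibrium} if it is a Schwartz function and, for some $1<\varsigma<2$,
\[
\|\la v\ra^3\pt^\alpha\mu\|_{L^2}\le C^{|\alpha|+1}(\alpha!)^\varsigma\qquad\text{for all }\alpha .
\]

\begin{thm}\label{thm:main}
Consider either VP or VPME. Let $\mu$ be a regular equilibrium which is not a nonincreasing function of $|v-v_0|$ for any $v_0$. Then there exist $c>0$ and $k_*\in\ZZ^3\setminus\{0\}$ with the following property. For all $s,m\in\mathbb N$ and $\e>0$ there is a smooth probability density $f_0>0$ with $\|f_0-\mu\|_{s,m}<\e$ whose solution satisfies, at some time $t>0$,
\begin{equation}\label{eq:large}
|\widehat\rho(t,k_*)|>c,\qquad|\widehat E(t,k_*)|>c .
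\end{equation}
In particular $\|f(t)-\mu\|_{L^1}>c$ and $\|E(t)\|_{L^2}>c$.
\end{thm}

Say that $\mu$ is \emph{$(s,m)$-stable} if $\sup_{t\ge0}\|f(t)-\mu\|_{L^1}\to0$ as $\|f_0-\mu\|_{s,m}\to0$, where $f_0$ ranges over probability densities.

\begin{cor}\label{cor:iff}
Let $s\ge0$ and $m\ge10$. A regular equilibrium of VP or VPME is $(s,m)$-stable if and only if it is a nonincreasing function of $|v-v_0|$ for some $v_0$.
\end{cor}

\begin{remark}
All one-dimensional marginals of an anisotropic Maxwellian are Maxwellians, so it is Penrose stable. Its small analytic perturbations are damped \cite{MV,GI}. By Theorem~\ref{thm:main} it is unstable from every weighted Sobolev space to the weak topology, however small the anisotropy is.
\end{remark}

\begin{remark}
The constant $c$ does not depend on $s$, $m$ or $\e$. The proof gives no useful bound on the time $t$.
\end{remark}

\subsection{Strategy}

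We fix $m$, which we may assume to be large.

\subsubsection{The Scattering Cycle}

A \emph{profile} is a probability density $G(x,v)$ with $\inf\la v\ra^mG>0$ and $\|G\|_{s,m}<\infty$ for all $s$. Its average in $x$ is written $\la G\ra$. It is \emph{incoming}, with time $t_0\ge0$, if $G-\la G\ra$ is Schwartz and
\[
\int G(x-tv,v)\,dv=1\qquad\text{for }t\le-t_0 .
\]
We then write $f^G$ for the solution that equals $G(x-tv,v)$ for $t\le-t_0$. We say that $G$ \emph{scatters to} $g$ if the field of $f^G$ and its $x$-derivatives decay faster than any power of $t$, and $f^G(t,x+tv,v)\to g$ as $t\to\infty$. A function is \emph{planar} if it depends on $x$ only through $k_0\cdot x$. The vector $k_0\in\ZZ^3$ is chosen in Section~\ref{sec:cycle}, and all its components are nonzero.

Given $c_1,c_2,c_3\in C_c^\infty(\RR;\mathbb C)$ with $|c_i|<1$, the \emph{mirror} is the operator
\begin{equation}\label{eq:mirror}
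\mc M\big(\phi(v)e^{il\cdot x}\big)=\prod_{i=1}^3c_i(v_i)^{[l_i]}\,\phi(v)e^{-il\cdot x},
\end{equation}
where $c^{[n]}=c^n$ for $n\ge0$ and $c^{[n]}=\bar c^{\,|n|}$ for $n<0$. It fixes $\la G\ra$. In Section~\ref{sec:cycle} we choose it so that $\mu$ is an unstable fixed point of $G\mapsto\mc Mg$.

\subsubsection{Refocusing}

The main step shows that the dynamics can perform $\mc M$, up to a weakly small error, at an arbitrarily small cost in smooth norms. It can also deliver any sufficiently small additional perturbation $h$. This perturbation will carry everything that is needed for the later cycles.

\begin{prop}[Refocusing]\label{prop:refocus}
Let $G$ be a planar incoming profile with time $t_0$, which scatters to $g$. Let $s\in\mathbb N$ and $\delta>0$. There exist a probability measure $\pi$ on $\TT^3$, supported in $\{|x|\le\delta\}$, and a neighbourhood $\mc V$ of $0$ in the Schwartz space, such that the following holds. Suppose that
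\[
G^\sharp=\mc M(\pi*g)+h,\qquad h\in\mc V,\quad\la h\ra=0,
\]
is an incoming profile with time $t_0^\sharp$. Then there are times $T_J$ and incoming profiles $G_J$ with time $t_0+1$ such that $\la G_J\ra=\la G\ra$, $\|G_J-G\|_{s,s}\le\delta$ and
\[
f^{G_J}(2T_J+t)\rightharpoonup f^{G^\sharp}(t)\qquad\text{as }J\to\infty,\text{ for all }t\ge-t_0^\sharp .
\]
The corresponding electric fields converge in $L^2$.
\end{prop}

\subsubsection{Remarks on Notation}

The function $\chi$ is a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. From Section~\ref{sec:optics} on, $A\ll B$ means that $B$ is a sufficiently large fixed integer power of the large integer $A$. A quantity is \emph{negligible} if it is smaller than every negative power of the large parameter under discussion, and the same holds for its derivatives. A function $P$ has \emph{scale $\lambda$ and size $\delta$} if
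\[
|v^\beta\pt^\alpha P|\le C_{\alpha\beta}\,\delta\,\lambda^{|\alpha|+|\beta|}\qquad\text{for all }\alpha,\beta .
\]
For a family of Fourier coefficients, multiplication by the wave vector counts as a derivative.

In the variables $P(t,x,v)=f(t,x+tv,v)$, the Vlasov equation reads
\begin{equation}\label{eq:profile}
\pt_tP+E(t,x+tv)\cdot(\nabla_v-t\nabla_x)P=0 ,
\end{equation}
and the time derivative of $f$ becomes $\mc D=\pt_t-v\cdot\nabla_x$. Commuting $\mc D$ with \eqref{eq:profile} produces only time derivatives of $E$. Thus time derivatives of $f$ cost no powers of $|v|$, provided that this is true initially.

For example, suppose that $G$ scatters to $g$. The flow of \eqref{eq:profile} differs from the identity by a map that is bounded with all its derivatives, so $g$ is a profile. If $\mc D^{j-1}P$ is bounded in every norm $\|\cdot\|_{s,m}$, then $\pt_t^j\rho=-\nabla\cdot\int v\,\pt_t^{j-1}f\,dv$ decays rapidly, and so $\mc D^jP$ is bounded too. Therefore all derivatives of $E$ decay rapidly, and
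\begin{equation}\label{eq:slow}
\|(v\cdot\nabla_x)^jg\|_{s,m}<\infty\qquad\text{for all }j,s .
\end{equation}

\section{Instability of the Scattering Cycle}\label{sec:cycle}

We call an incoming profile $G$ \emph{good} if $f^G$ satisfies \eqref{eq:large} at some time. The purpose of this section is the following statement.

\begin{prop}\label{prop:cycle}
Let $\mu$ be as in Theorem~\ref{thm:main}. There exist $k_0$, $\mc M$, $k_*$ and $c$ such that, for all $s$, $m$ and $\e$, there are sets $\mc G_{-n},\dots,\mc G_0$ of planar profiles with these properties.
\begin{enumerate}[(i)]
\item $\mc G_{-n}$ contains an incoming profile $G$, with time $t_0$, such that $\|f^G(-t_0-1)-\mu\|_{s,m}<\e$.
\item For each $G\in\mc G_j$ there are incoming profiles $G+h_i\in\mc G_j$ with $\la h_i\ra=0$ and $h_i\to0$ in the Schwartz space.
\item If $j<0$, each incoming $G\in\mc G_j$ scatters to some $g$. Moreover $\mc M(\pi*g)\in\mc G_{j+1}$ for all probability measures $\pi$ supported close enough to $0$.
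\item The incoming elements of $\mc G_0$ are good.
\end{enumerate}
\end{prop}

\subsection{Choice of the Direction}

\begin{lem}\label{lem:geom}
There are points $v_\pm$ and a unit vector $e\perp v_+-v_-$ with $\pm e\cdot\nabla\mu(v_\pm)>0$.
\end{lem}

\begin{proof}
Suppose not. For any two noncritical points $v\ne v'$, the projections of $\nabla\mu(v)$ and $\nabla\mu(v')$ on $(v-v')^\perp$ are then linearly dependent. Hence the lines $v+\RR\nabla\mu(v)$ are pairwise coplanar. Such a family of lines is coplanar, parallel or concurrent. It is not coplanar, since it covers an open set. It is not parallel, since $\mu$ would then depend on only one coordinate. So the lines meet at a point $v_0$, and $\mu=\varphi(|v-v_0|)$. By assumption $\varphi'$ takes both signs. A plane passing close to $v_0$, but not through it, now provides $v_\pm$ and $e$. This is a contradiction.
\end{proof}

After a small perturbation, $e$ is a rational direction and all components of $e$ and of $v_+-v_-$ are nonzero. Let $k_0\in\ZZ^3$ be a positive multiple of $e$, so long that $\kappa=|k_0|^{-2}$ is small in terms of $\mu$. Write $y=k_0\cdot x$, $u=e\cdot v$ and $z=v-ue$. For planar $h=\sum h_n(u,z)e^{iny}$, put $\bar h=\int h\,dz$ and
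\[
|h|_\lambda=\big\|e^{\lambda\la D_{y,u}\ra^{1/2}}h\big\|+\big\|e^{\lambda\la D_{y,u}\ra^{1/2}}(uh)\big\| ,
\]
with norms in $L^2(\la z\ra^4dy\,du\,dz)$. In the rest of this section a star denotes complex conjugation.

\subsection{Landau Damping with a Small Loss}

In this subsection time is multiplied by $|k_0|$. The linearised Poisson equation is $\widehat U_n=\kappa_n\widehat\rho_n$, where $\kappa_n^{-1}$ equals $|k_0|^2n^2$ for VP and $|k_0|^2n^2+1$ for VPME. Taking the Fourier transform in time of the linearised density equation, we find the linear scattering operator on real functions:
\[
(Sh)_0=h_0,\qquad(Sh)_n=h_n+\gamma_n(u)\,\bar h_n(u)\,\pt_u\mu,\qquad
\gamma_n(u)=\frac{2\pi i\kappa_n}{1+\kappa_n\int_0^\infty r\,\widehat{\bar\mu}(r)e^{iru}dr}\quad(n\ge1).
\]
The number of cycles will be unbounded, so we need to know how the damping estimates depend on the loss of regularity. The proof below follows the method of \cite{GNR,GI}.

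\begin{lem}\label{lem:LD}
There is a constant $C$ such that the following holds whenever $\frac12\le\lambda-\delta<\lambda\le2$. If $G=\mu+h$ is a planar incoming profile and $\e=|h|_\lambda\le\delta^C/C$, with $\delta\le\frac12$, then $G$ scatters to a profile $g$ with
\[
|g-\mu-Sh|_{\lambda-\delta}\le C\delta^{-C}\e^2 .
\]
The Fourier coefficients of $\rho$ and $E$ differ from their linearisations by at most $C\delta^{-C}\e^2$.
\end{lem}

\begin{proof}
Let $\lambda(t)$ decrease from $\lambda-\delta/4$ to $\lambda-\delta/2$, with $\lambda'=-c\delta\la t\ra^{-5/4}$. Put $A(t,\xi)=e^{\lambda(t)\la\xi\ra^{1/2}}$ and $\xi_n(t)=(n,nt)$. For $|\xi|\le|\xi'|$ we have
\begin{equation}\label{eq:A}
A(\xi+\xi')+\la\xi'\ra^{1/2}|A(\xi+\xi')-A(\xi')|\le CA(\xi)A(\xi')e^{-c|\xi|^{1/2}} .
\end{equation}
We show that, for a suitable $\Theta=C\delta^{-C}\e$, the bound
\begin{equation}\label{eq:boot}
|\widehat\rho_n(t)|\le\Theta\la t\ra^{-4}A(t,\xi_n(t))^{-1},\qquad n\ne0,
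\end{equation}
is preserved by the Picard iteration. This iteration starts from $\rho=1$ and converges on bounded time intervals.

By \eqref{eq:A}, $\sup_nA(t,\xi_n)|\widehat U_n|$ is an algebra norm, uniformly in $t$. Solving \eqref{eq:P} by contraction, we see that $n^2\widehat U_n$ obeys \eqref{eq:boot} with constant $C\kappa\Theta$. Its nonlinear part obeys it with constant $C\Theta^2$.

Let $\mu+h(t)$ solve \eqref{eq:profile} with this field. We make an energy estimate on $Ah$ and $A(uh)$, in which the transport term appears as a commutator. Where the field has the lower frequency, the difference in \eqref{eq:A} bounds its contribution by $C\Theta\la t\ra^{-3}\|\la D\ra^{1/4}Ah\|^2$, and likewise for $uh$. This is absorbed by the term containing $\lambda'$ if $\Theta\le c\delta$. Where the field has the higher frequency, we use the $\ell^2$ norm of $A\widehat E_n$ and sum over the other frequency by \eqref{eq:A}. The terms $Eh$, $E\pt_u\mu$ and $Eu\pt_u\mu$ are bounded by \eqref{eq:A} as well. We obtain $|h(t)|_{\lambda(t)}\le C(\e+\Theta)$. Sobolev embedding in the frequency variable then gives $A|\widehat{\bar h}|\le C(\e+\Theta)$.

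The new density is
\[
\widehat\rho_n(t)=\widehat{\bar h}_n(-\infty,nt)-\sum_{l\ne0}\int_{-\infty}^tnl(t-s)\,\widehat U_l(s)\,\big(\widehat{\bar\mu+\bar h}\big)_{n-l}(s,nt-ls)\,ds .
\]
In the norm of \eqref{eq:boot}, the first term is at most $C\delta^{-C}\e$, and the term containing $\mu$ is at most $C\kappa\Theta$. The rest is at most $C(\e+\Theta)\Theta$ times
\[
\sum_{l\neq0}\int_{-\infty}^t\frac{|n|(t-s)}{|l|}\frac{\la t\ra^4}{\la s\ra^4}\,e^{-c\min(|\xi_l(s)|,|\xi'|)^{1/2}}e^{-Z}\,ds ,
\]
where $\xi'=\xi_n(t)-\xi_l(s)$ and $Z=(\lambda(s)-\lambda(t))\la\xi_n(t)\ra^{1/2}$. We claim that this is at most $C\delta^{-C}$.

Where $|\xi_l(s)|\le|\xi'|$, there is rapid decay in $l$ and $s$, and
\[
Z\ge c\delta\la s\ra^{-2}\min(1,t-s)\la\xi_n(t)\ra^{1/2}.
\]
For $t-s\ge1$ this gives rapid decay in $n$ and $t$. For $t-s\le1$ we use $\int_0^1|n|r(1+r|n|^{1/2})^{-3}dr\le C$.

Where $|\xi'|\le|\xi_l(s)|$, there is rapid decay in $\xi'$. The ratios $|n|/|l|$ and $\la t\ra/\la s\ra$, and their inverses, are at most $C\la\xi'\ra$. Taking $\xi'$ as the variable of summation and integration, it suffices to prove that $|l|^{-1}(t-s)e^{-Z}\le C\delta^{-C}\la\xi'\ra^C$. Since $l(t-s)=(nt-ls)-(n-l)t$, this is clear if $n=l$ or $|t|\le2|\xi'|$. Otherwise $|t|/2\le|l|(t-s)\le2\la\xi'\ra|t|$, and hence
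\[
Z\ge c\delta\la\xi'\ra^{-C}(|t|/l^2)^{1/4},
\]
which again gives the bound. The claim follows, and so does \eqref{eq:boot}.

The difference between $\rho$ and its linearisation solves the linear density equation with a source of norm $C\delta^{-C}\e^2$. It therefore satisfies \eqref{eq:boot} with this constant. Finally, we integrate \eqref{eq:profile} in time, and absorb the derivative falling on $h$ in the remaining loss $\delta/2$.
\end{proof}

\subsection{Linear Instability}

On real planar functions the mirror acts by $(\mc Mh)_n=\mathsf c(v)^nh_n^*$ for $n\ge1$, where $\mathsf c=\prod_ic_i^{[-k_{0,i}]}$. This is a reflection in $y$ followed by convolution with a Poisson kernel. In particular it maps planar profiles to planar profiles whose nonzero modes have compact support. Let $\mc A=\mc MS$.

\begin{lem}\label{lem:lin}
The mirror can be chosen so that, for some $1<\varrho_0<\varrho_1<\varrho_2<\varrho_3<\varrho_0^2$:
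\begin{enumerate}[(i)]
\item $|\mc Mh|_\lambda\le C|h|_\lambda$ and $|\mc A^jh|_\lambda\le C\varrho_3^j|h|_\lambda$ for $j\ge0$ and $0\le\lambda\le3$;
\item there are real planar functions $\phi_j$, $j\le0$, with $\mc A\phi_{j-1}=\phi_j$, $\la\phi_j\ra=0$ and $\bar\phi_0\ne0$. They are $O(\varrho_2^j)$ in the norm $|\cdot|_3$ and in every Schwartz seminorm.
\end{enumerate}
\end{lem}

\begin{proof}
For each $u$, $\mc A$ restricts to a real-linear operator $\mc A(u)$ on the functions in $L^2(\la z\ra^4dy\,dz)$ with zero mean in $y$. It is the sum of the strict contraction $\mc M(u)$ and a compact operator. We first arrange that its complexification has an eigenvalue outside the unit disc at $u_0=e\cdot v_\pm$.

Let $B_\pm=I_1^\pm\times I_2^\pm\times I_3^\pm$ be small cubes centred at $v_\pm$. The components of $e$ and $v_+-v_-$ are nonzero, so the six mixed products of these intervals miss the plane $u=u_0$. Let $a_\pm$ be the integral of $\pt_u\mu$ over the section of $B_\pm$ by this plane, so that $\pm a_\pm>0$. With $\gamma=\gamma_1(u_0)$ and $z_\pm=\frac12\pm\gamma/|\gamma|$, we have
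\[
|z_\pm+\gamma a_\pm|^2-|z_\pm|^2\ge|\gamma||a_\pm|>0 .
\]
Hence there are $\zeta_0>1$ and $|\mathsf c_\pm|<1$ such that
\begin{equation}\label{eq:eig}
\zeta_0z_\pm=\mathsf c_\pm(z_\pm+\gamma a_\pm)^* .
\end{equation}
For the moment let $c_i$ be step functions, supported on $I_i^+\cup I_i^-$, with $|c_i|<1$ and $\mathsf c=\mathsf c_\pm$ on $B_\pm$.

Working on the harmonic $n=1$ at $u=u_0$, consider the map of $\mathbb C=\RR^2$ given by
\[
Q(\zeta)\omega=\sum_{j\ge1}\zeta^{-j}\int\mc M^j(\omega\gamma\,\pt_u\mu)\,dz .
\]
It is a power series in $1/\zeta$ with real $2\times2$ matrices as coefficients. The function $\det(1-Q(\zeta))$ is holomorphic for $|\zeta|>1$ and tends to $1$ at infinity. Its zeros are eigenvalues of $\mc A(u_0)$. Iterating \eqref{eq:eig} gives $Q(\zeta_0)1=z_++z_-=1$, so $\zeta_0$ is a zero. By Hurwitz's theorem, a zero persists if we mollify the $c_i$ slightly. We do so with a compactly supported kernel of Gevrey order $\varsigma$.

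Now $\mc A(u)$ is compactly supported and of Gevrey order $\varsigma$ in $u$. Its spectral radius is upper semicontinuous, and attains a maximum $\varrho>1$ at some $u_1$. Choose the $\varrho_i$ close to $\varrho$, with $\varrho_2<\varrho<\varrho_3$. Since $\varsigma<2$, a compactly supported operator-valued multiplier of Gevrey order $\varsigma$ that preserves $|n|$ is bounded for $|\cdot|_\lambda$. This applies to $\mc M(u)$, and uniformly to $(\zeta-\mc A(u))^{-1}-\zeta^{-1}$ for $|\zeta|=\varrho_3$. Cauchy's formula gives (i).

Let $\mc C\subset\{|\zeta|>\varrho_2\}$ consist of small circles around the eigenvalues of $\mc A(u_1)$ of modulus $\varrho$. Their spectral subspace contains a real element $\phi$, with a single value of $|n|$, such that $\bar\phi\ne0$. Otherwise $\mc A(u_1)$ would equal the contraction $\mc M(u_1)$ on this subspace. With a Gevrey cutoff $\psi$ supported near $u_1$, set
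\[
\phi_j=\frac{\psi(u)}{2\pi i}\oint_{\mc C}\zeta^j(\zeta-\mc A(u))^{-1}\phi\,d\zeta .
\]
In this integral the resolvent may be replaced by $(\zeta-\mc M)^{-1}\mc M(S-1)(\zeta-\mc A)^{-1}$. This shows that $\phi_j$ is also smooth and compactly supported in $z$, with the bounds in (ii).
\end{proof}

\subsection{Nonlinear Instability}

We pass from linear to nonlinear growth in the usual way; compare \cite{GS,Grenier}.

\begin{proof}[Proof of Proposition~\ref{prop:cycle}]
Let $w$ be the probability density proportional to $\la v\ra^{-m}$. For $\e_0$ small and $n$ large, the functions
\[
\ell_j=\e_0\phi_j+\varrho_1^{-n}(w-\mu),\qquad-n\le j\le0,
\]
form an orbit of $\mc A$. Put $\lambda_0=1$ and $\lambda_j=\lambda_{j+1}+1/(2j^2)$ for $j<0$. We consider chains $G_{-n},\dots,G_j$ of planar profiles with $G_i-\la G_i\ra$ Schwartz. For $i<j$ we require $G_i$ to be incoming and to scatter to some $g_i$. We also require
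\[
|G_{-n}-\mu-\ell_{-n}|_{\lambda_{-n}}<\varrho_3^{-2n},\qquad|G_{i+1}-\mc Mg_i|_{\lambda_{i+1}}<\varrho_3^{-2n}.
\]
Let $\mc G_j$ be the set of endpoints of such chains.

We claim that $|G_j-\mu-\ell_j|_{\lambda_j}\le C_1\e_0^2\varrho_3^j$. If this holds for the earlier indices, and $C_1\e_0\le1$, then $|G_i-\mu|_{\lambda_i}\le C\e_0\varrho_0^i$ for large $n$. Lemmas~\ref{lem:LD} and~\ref{lem:lin} then give
\[
|G_j-\mu-\ell_j|_{\lambda_j}\le C\varrho_3^j\Big(n\varrho_3^{-n}+\e_0^2\sum_{i<0}|i|^C(\varrho_0^2/\varrho_3)^i\Big),
\]
which proves the claim. In particular Lemma~\ref{lem:LD} applies at every step, and (iii) follows.

Since $\bar\phi_0\ne0$, the linearised density and field generated by $\phi_0$ have a nonzero Fourier coefficient at some mode $k_*$ and some time. Lemma~\ref{lem:LD} gives (iv), with $c$ proportional to $\e_0$, once $\e_0$ is small in terms of $\mu$.

For (ii), cut off smoothly the Fourier transform in $u$ of $G-\la G\ra$. For (i), take $\mu+\ell_{-n}$ and cut off $\phi_{-n}$ in the same way at frequency $n^3$. The error is $O(e^{-cn^{3/2}})$ in $|\cdot|_2$. The result is a profile because $\varrho_1<\varrho_2$, and it is incoming with $t_0=2n^3$. Thus $\|f^G(-t_0-1)-\mu\|_{s,m}\le Cn^{3s}\varrho_1^{-n}$, which tends to $0$.
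\end{proof}

\section{Refocusing in the Two-Scale Limit}\label{sec:optics}

We now fix $G$, $g$, $s$ and $\delta$ as in Proposition~\ref{prop:refocus}. We may assume that $s\ge m$, and that $\delta$ is small enough to preserve the positivity of $G$. The refocusing will take a time $2T$, and will use kicks of size $1/T$. This section treats the limiting model as $T\to\infty$.

\subsection{Lenses and Signals}

A function $P(x,w,v)$, with $(x,w)\in\TT^6$, stands for the profile $P(x,Tv,v)$. At time $t=\tau T$ the particle labelled $(x,w)$ is at $X(\tau)=x+\tau w$. A \emph{packet} $(k,n)$ is a function $\phi(v)e^{i(k\cdot x+n\cdot w)}$. It contributes to the density only when $n=\tau k$.

A \emph{lens} is given by $b\in\ZZ^3$, $K\in\mathbb N$ and a real function $\beta(\theta,b\cdot v)$ with zero mean in $\theta$. It acts at time $\tau=1/K$ by the volume-preserving map
\[
(x,w)\mapsto(x-b\beta/K,\;w+b\beta),\qquad\theta=b\cdot(Kx+w).
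\]
It therefore multiplies the packet $(k,n)$ by
\begin{equation}\label{eq:phase}
\exp\big(i\,b\cdot(k/K-n)\,\beta\big).
\end{equation}

For a finite system of lenses, $X(\tau)$ is a broken line. Let $\mc I$ be the set of pairs $(k,\tau)$ with $k\in\ZZ^3\setminus\{0\}$, $\tau\in[0,2]$ and $\tau k\in\ZZ^3$. For such a pair, $e_{k,\tau}=e^{ik\cdot X(\tau)}$ is a function of the initial label in $\TT^6$ and of $v$. The \emph{signals} of an initial function $P$ are
\[
\mc SP(k,\tau,v)=\int P\,\overline{e_{k,\tau}}\,dx\,dw .
\]
We use two kinds of lenses.

\emph{The mirror.} It consists of three lenses, with $K=1$, with $b$ the $i$th coordinate vector, and with $\beta_i=2\arg(1+c_i(v_i)e^{-2i\theta})$. With $\zeta=e^{i\theta}$,
\begin{equation}\label{eq:blaschke}
e^{i\beta_i}=\zeta^{-2}\,\frac{\zeta^2+c_i}{1+\bar c_i\zeta^2},\qquad\inf\pt_\theta\beta_i>-2 .
\end{equation}

\emph{Levels.} A level converts fast oscillations in $x$ into oscillations in $w$. Given its \emph{range} $M$, let $z=M^2$, and let $b_1,b_2,b_3$ be the columns of
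\[
B=\mathsf L\mathsf L^{\mathsf T},\qquad\mathsf L=\begin{pmatrix}1&0&0\\z&1&0\\z^3&z&1\end{pmatrix}.
\]
They form a basis of $\ZZ^3$, and we write $n=\sum n^ib_i$. For $M$ large and $0<|n|\le M$,
\begin{equation}\label{eq:generic}
n^i\ne0,\qquad b_i\cdot n\ne0,\qquad b_2\cdot(n-n^3b_3)\ne0 .
\end{equation}
Indeed, each of these linear forms has as coefficients three polynomials in $z$ of distinct degrees. For $n^1,n^2,n^3$ the degrees are $(6,4,3)$, $(4,2,1)$, $(3,1,0)$, and for the last form they are $(13,11,10)$. With absolute exponents, choose
\[
M\ll R\ll L\ll K_3\ll Q_3\ll K_2\ll Q_2\ll K_1\ll Q_1\ll1/\eta .
\]
The level consists of the three lenses $(b_i,K_i,\beta_i)$, where
\[
\beta_i(\theta,u)=\eta\,\chi(u/R)\sum_{1\le|\nu|\le R}e^{i\nu(\theta+L_iu)},\qquad L_1=L_2=0,\quad L_3=L .
\]
The numbers $Q_i$ are used in Section~\ref{sec:approx}.

Take $M_0$ large and levels of ranges $M_1,M_2,\dots$, with $M_0\ll M_1$ and $1/\eta_j\ll M_{j+1}$. Levels of higher index act earlier. Let $\mc S_j$ denote the signals for the system formed by the mirror and the levels $1,\dots,j$. By \eqref{eq:generic}, any three vectors among $k_0$ and the lens directions are linearly independent.

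A packet $\phi(v)e^{il\cdot x}$ is \emph{transparent} if $l$ is not parallel to $k_0$ and $\widehat\phi$ vanishes near the plane spanned by $k_0$ and $l$. Its integrals over velocity lines normal to that plane vanish. They remain zero under any planar field, so the packet then has zero density at all times.

In the next statement $\pi_j$ is a probability measure supported in $\{|x|\le\eta_j\}$, defined in Subsection~\ref{sub:level}.

\begin{prop}\label{prop:limit}
If $M_0$ is large, there is an open Schwartz neighbourhood $\mc V$ of $0$ with the following property. Let $J\ge1$, let $\pi'$ be a probability measure, and let $h\in\mc V$ with $\la h\ra=0$. Then there is a real finite sum $d$ of transparent packets, whose norms $\|\cdot\|_{s,s}$ add up to at most $\delta$, such that for $\tau>0$
\[
\mc S_J(\pi'*g+d)(k,\tau,\cdot)=\mathbf 1_{\tau=2}\,\big[\mc M(\pi_1*\dots*\pi_J*\pi'*g)+h\big]_k+\sigma_J .
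\]
The function $d$ has scale $M_{J+1}$ and size $1$. The error $\sigma_J$ is $O(M_J^{-N})$ in every Schwartz seminorm, for every $N$. These bounds are uniform in $J$, in $\pi'$, and for $h$ in bounded sets.
\end{prop}

\subsection{Prescribing the Signals}

\begin{lem}\label{lem:gram}
Let $M_0$ be large, and let $\lambda\ge\max(M_0,1/\eta_j)$, with the convention $\eta_0=1$.
\begin{enumerate}[(i)]
\item If $P$ is independent of $w$, then $\mc S_0P(k,\tau)=\mathbf 1_{\tau=2}(\mc MP)_k$ for $\tau>0$.
\item If $\sigma$ has scale $\lambda$ and size $1$, and vanishes at $\tau=0$, then $\sigma=\mc S_jH$ for some $H$ of scale and size $\lambda^C$. The function $H$ contains no packet with $n=0$.
\item For all $N$ and $\alpha$,
\[
|\pt_v^\alpha\mc S_j(e^{i(l\cdot x+n\cdot w)})(k,\tau,v)|\le C_{N\alpha}(\lambda\la n\ra)^{C(N+|\alpha|)}(1+|k-l|+\tau|l|)^{-N}.
\]
\item If $P(x,v)$ is planar, then $\mc S_jP=0$ for $\tau>0$ and $|v|\ge\lambda$.
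\end{enumerate}
\end{lem}

\begin{proof}
Consider first the mirror alone, and the Gram matrix of the functions $e_{k,\tau}$ in $L^2(\TT^6)$. Those with $\tau\le1$ are orthonormal, and so are those with $\tau\ge1$. Let $\tau'<1<\tau$, and work in one coordinate, with $l>0$. The mirror multiplies $e_{l,\tau'}$ by $e^{ip\beta}$, where $p=l(1-\tau')$ is an integer. By \eqref{eq:blaschke}, this factor has only harmonics $\nu\ge-2p$, and the lowest one has coefficient $c_i^p$. The resulting mode $k=l+\nu$ gives a signal at time $\tau$ only if $k(\tau-1)=-p$. Since $k\ge l-2p\ge-p$, this forces $\tau'=0$, $\tau=2$ and $k=-l$. The case $l<0$ is conjugate, and a coordinate with $l=0$ is unchanged.

This proves (i). It also shows that the Gram matrix is the identity apart from $2\times2$ blocks, whose off-diagonal entries have modulus at most $\max_i\|c_i\|_\infty<1$. Thus it is uniformly invertible on $\ell^2(\mc I)$.

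For the full system and $\tau'<\tau$, let $(x',w')$ be the label of the chord joining $X(\tau')$ to $X(\tau)$. In terms of the label $(x,w)$ at time $\tau'$,
\[
w'=w+\sum_{\tau'<1/K<\tau}\frac{\tau-1/K}{\tau-\tau'}\,b\beta,\qquad x'=x-\tau'(w'-w),
\]
where the sum is over lenses. For the mirror alone, the Jacobian in each coordinate is either $1$ or
\[
1+\frac{(\tau-1)(1-\tau')}{\tau-\tau'}\,\pt_\theta\beta_i .
\]
The fraction is at most $\frac12$. By \eqref{eq:blaschke} the chord map is therefore a diffeomorphism of $\TT^6$, uniformly in $\tau,\tau',v$. The levels change it by $O(\sum_i\eta_i^{1/2})$ in $C^9$. Its derivatives of order $N$, including those in $v$, are at most $C_N\lambda^N$.

Let $\mc J_{\tau'\tau}$ be the Jacobian of its inverse. The Gram entry is the Fourier coefficient of $\mc J_{\tau'\tau}$ at $a-a'$, where $a=(k,\tau k)$ and $a'=(l,\tau'l)$. It differs from the entry for the mirror by $o(1)\la a-a'\ra^{-7}$ as $M_0\to\infty$. By Schur's test the Gram matrix $\mathsf G$ remains uniformly invertible. The same test bounds its $N$-fold commutators with $a$ and $\pt_v$ by $C_N\lambda^{CN}$, and hence those of $\mathsf G^{-1}$. Then $H=\sum(\mathsf G^{-1}\sigma)_{k,\tau}e_{k,\tau}$ satisfies (ii). Its packets with $n=0$ vanish, since they are its signals at $\tau=0$ and its average.

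For (iii), use chord coordinates with $\tau'=0$, so that $x'=x$. The signal is then the Fourier coefficient of $e^{in\cdot w}\mc J_{0\tau}$ at $(k-l,\tau k)$.

For (iv), at most two lenses are nontrivial at such a velocity, since any three lens directions are independent. Their directions are independent of $k_0$. The component of $\tau k-n$ along $k_0$ therefore cannot vanish for a packet issued from a nonzero mode of $P$. The zero mode of $P$ is invariant.
\end{proof}

\subsection{The Action of One Level}\label{sub:level}

Fix a level. For $|\bar k|,|\bar n|\le M$, put
\begin{equation}\label{eq:l}
l=\bar k-\sum_iK_i\bar n^ib_i .
\end{equation}
We follow the packets $(k,n)$ with coordinates
\begin{equation}\label{eq:descend}
k^i=l^i+p_iQ_i+\nu_iK_i,\qquad n^i=\nu_i,\qquad|p_i|,|\nu_i|\le R^2 .
\end{equation}
In this section $p_i=0$. We call the coordinate $i$ \emph{trivial} if $l^i=p_i=\nu_i=0$. By \eqref{eq:generic}, no coordinate is trivial unless $\bar k=\bar n=0$. The intervals $I_i=[R^{-3}Q_i^{-1},R^3K_i^{-1}]$ are disjoint subsets of $(0,R^{-2})$.

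\begin{lem}\label{lem:arith}
Either $(k,n)=(\bar k,\bar n)$, or $|k|\ge K_3/R^2$. If the coordinate $i$ is not trivial and $\tau\in(0,R^{-2}]\setminus I_i$, then $\tau k^i\ne n^i$. If moreover $n^i\ne0$, then $|\tau k^i-n^i|\ge\frac12$.
\end{lem}

\begin{proof}
If $p_i=0$ and $\nu_i=\bar n^i$, then $|k^i|=|\bar k^i|\le R$. Otherwise $K_i/2\le|k^i|\le2R^2Q_i$. This gives the first statement. Outside $I_i$ we have either $|\tau k^i|\le\frac12$ or $|\tau k^i|\ge R^3/2$. Since $k^i=n^i=0$ only for a trivial coordinate, the other statements follow.
\end{proof}

We call packets with $|k|\ge K_3/R^2$ \emph{high}. Expand \eqref{eq:phase} in powers of $\eta$. Up to a negligible error, the level maps $\phi e^{il\cdot x}$ to a sum of packets \eqref{eq:descend}. The only one which is not high is
\begin{equation}\label{eq:transfer}
\vartheta_l(v)\,e^{i\bar n^3Lb_3\cdot v}\,\phi(v)\,e^{i(\bar k\cdot x+\bar n\cdot w)},
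\end{equation}
and $\vartheta_l$ is constant for $|v|\le M$.

If $\bar n=0$, this constant is the product of the means of $e^{il\cdot b_i\beta_i/K_i}$. It is the multiplier of convolution with a probability measure supported in $\{|x|\le\eta\}$. For level $j$ we call that measure $\pi_j$. Its multiplier is $1+O(M\eta)$ for $|l|\le M$, and we write $\pi_j^{-1}$ for the inverse on these modes.

If $\bar n\ne0$, the coefficient of $i\beta_i$ in \eqref{eq:phase}, along the path leading to \eqref{eq:transfer}, is
\[
-b_i\cdot\sum_{i'\le i}\bar n^{i'}b_{i'}+o(1).
\]
The main term is a nonzero integer by \eqref{eq:generic}. Each lens contains the harmonic $\bar n^i$ with coefficient $\eta$, so $|\vartheta_l|\ge\eta^3/8$ for $|v|\le M$.

Suppose now that $\widehat\phi$ is supported within distance $M$ of $-\bar n^3Lb_3$. We have $|\det(k_0,l,b_3)|\ge K_1/2$ and $|k_0\times l|\le R^3K_1$. Since $L\gg R$, the packet $\phi e^{il\cdot x}$ is transparent.

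\begin{lem}\label{lem:level}
The following identities hold for $\tau>0$, up to errors that are negligible in $M_j$ in every Schwartz seminorm.
\begin{enumerate}[(i)]
\item $\mc S_jP=\mc S_{j-1}(\pi_j*P)$, if $P=\pi'*g$ or if $P(x,v)$ has scale and size $M_j^{1/2}$.
\item Let $H$ have scale and size $M_j^{1/2}$, and no packet with $n=0$. Then $\mc S_jd=\mc S_{j-1}H$ for a finite sum $d$ of transparent packets. The function $d$ is linear in $H$, and has scale $1/\eta_j$ and size $\eta_j^{-4}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:gram}(iv) we may cut off $g$ at $|v|\sim1/\eta_j$. We may also discard modes larger than $M_j$. By Lemma~\ref{lem:arith} there are no signals for $0<\tau\le R^{-2}$. By Lemma~\ref{lem:gram}(iii), high packets give negligible signals for $\tau\ge R^{-2}$. Only \eqref{eq:transfer} remains. The values of $\vartheta_l$ for $|v|>M_j$ do not matter, either by rapid decay or by Lemma~\ref{lem:gram}(iv). This proves (i).

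For (ii), cut off the modes and the $v$-frequencies of $H$ at $M_j$. Divide each amplitude by $\vartheta_l(0)e^{i\bar n^3Lb_3\cdot v}$, and place it at the mode \eqref{eq:l}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
We use an iteration with smoothing, in the manner of Nash. Let $\Pi_j$ be the spectral projector of $|k|^2+|v|^2-\Delta_v$ on $[0,M_{j-1}^2]$, acting on signals. We construct $d_j$, starting from $d_0=0$. For $\tau>0$, let $\sigma_j$ be the difference between
\[
\mc S_j(\pi_{j+1}*\dots*\pi_J*\pi'*g+d_j)
\]
and the desired signals, and set $\sigma_j=0$ at $\tau=0$. By Lemma~\ref{lem:gram}(i), $\sigma_0=-\mathbf 1_{\tau=2}h_k$.

Suppose that $\|\sigma_{j-1}\|_{\ell^2L^2}\le1$. Lemma~\ref{lem:gram}(ii) gives $H$ with $\mc S_{j-1}H=-\Pi_j\sigma_{j-1}$. Let $d_j'$ be the corresponding function in Lemma~\ref{lem:level}(ii), and put $d_j=\pi_j^{-1}d_{j-1}+d_j'$. Then
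\[
\sigma_j=(1-\Pi_j)\sigma_{j-1}+\mc E_j=(1-\Pi_j)\Big(\sigma_0+\sum_{i<j}\mc E_i\Big)+\mc E_j ,
\]
where $\mc E_j$ is negligible in $M_j$, with constants independent of $j$. Hence, for every $N$, there is a Schwartz seminorm $[\cdot]_N$ such that
\[
\|\sigma_j\|_{\ell^2L^2}\le C_NM_j^{-N}\big([h]_N+M_0^{-1}\big),\qquad j\ge1,
\]
and similarly for the other seminorms of $\sigma_j$. This closes the induction.

The norms $\|\cdot\|_{s,s}$ of the packets of $d_j'$ add up to at most $C_sM_j^{Cs}\|\sigma_{j-1}\|_{\ell^2L^2}$. The factors $\pi_i^{-1}$ multiply them by at most $2$ in total. Since $M_j$ is a fixed power of $M_{j-1}$, we conclude by choosing first $N$, then $M_0$, and then $\mc V$.
\end{proof}

\section{Construction of Approximate Solutions}\label{sec:approx}

Let $\pi=\pi_1*\pi_2*\cdots$, and let $G^\sharp$ be as in Proposition~\ref{prop:refocus}. Write \eqref{eq:P} as $\rho=\mc P(U)$, where
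\[
\mc P(U)=1-\Delta U\qquad\text{or}\qquad\mc P(U)=\frac{e^U}{\int e^U}-\Delta U .
\]

\begin{prop}\label{prop:approx}
For every $N$ there is a sequence $T\to\infty$ for which the following holds on $I=[t_-,t_+]=[-t_0-1,2T-t_0^\sharp]$. There exist a smooth potential $U^a$, and a solution $F$ of the linear Vlasov equation with this potential and with $F(t_-)=G^a(x-t_-v,v)$, such that:
\begin{enumerate}
\item[(a)] $U^a$ vanishes for $t\le-t_0$. It is a sum of at most $T$ functions of $(t,b\cdot x)$, with $b\in\ZZ^3$ and $|b|\le T$. Moreover $\|U^a\|_\infty+\int\|\nabla U^a\|_\infty dt\le C$.
\item[(b)] The derivatives of order $r$ of these functions are at most $C_rT^{C_0(r+1)}$, where $C_0$ is absolute. The same holds for the $(x,v)$-derivatives of the flow and, with the weight $\la v\ra^m$, for the $(t,x,v)$-derivatives of $F$.
\item[(c)] Along any characteristic, the solution of $\ddot Y=-\nabla^2U^aY$ with $Y(t')=0$ and $\dot Y(t')=k$ satisfies $|Y(t)|\ge c(t-t')|k|$ for $t>t'$. Here $k$ is any vector in a small fixed cone around the third axis.
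\item[(d)] $\|\rho_F-\mc P(U^a)\|_{L^\infty_tC^1_x}\le T^{-N}$.
\item[(e)] $G^a$ is incoming with time $t_0$, $\la G^a\ra=\la G\ra$ and $\|G^a-G\|_{s,s}\le C(G,s)\delta$. Moreover $F(t_+)\rightharpoonup f^{G^\sharp}(-t_0^\sharp)$.
\end{enumerate}
\end{prop}

We let $J\to\infty$ and set $\lambda=M_{J+1}$. To the levels $1,\dots,J$ we add one \emph{last level}, whose parameters $M,R,\dots,\eta$ carry no level index and whose measure is $\pi'$. We choose
\[
\lambda\ll M,\qquad1/\eta\ll V\ll t_*\ll T ,
\]
with exponents depending on $N$ and $s$. Each of the corrections below gains a fixed power of $T$, so it is repeated a number of times that depends only on $N$. We may therefore assume that the accumulated powers of $t_*$ are less than $T^{1/100}$. We write $A\lesssim B$ for an inequality up to such a power.

\subsection{Pulses}

A \emph{pulse} with wave vector $q$, time $t_q$ and amplitude $a(v)$, depending only on $q\cdot v$, is the field
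\[
E=\frac q{|q|}\,\epsilon(t-t_q)e^{iq\cdot x}+\text{c.c.},\qquad\text{where }\int\epsilon(t')e^{it'q\cdot v}dt'=a(v).
\]
It gives a free particle the kick $\frac q{|q|}a(v)e^{iq\cdot(x+t_qv)}+\text{c.c.}$ We cut all pulses off to $|t-t_q|\le\lambda^2$, which changes their amplitudes negligibly. A lens with $\beta=\sum\beta_\nu e^{i\nu\theta}$ is realised by the pulses with $q=\nu Kb$, $t_q=T/K$ and $a=|b|\beta_\nu/T$, for $\nu\ge1$.

For $t\le t_*/2$, the field $-\nabla U^a$ is that of $f^G$, cut off smoothly between $t_*/4$ and $t_*/2$. Afterwards it consists of the pulses realising the levels and the mirror, and of the auxiliary pulses constructed next.

\subsection{Generating the Field of the Last Level}\label{sub:engine}

We work on the interval $t_*/2\le t\le T/R^2$. Put $t_i=it_*$ and
\[
y_i=Q_ib_i\cdot(x+t_iv),\qquad\theta_i=b_i\cdot\big(K_ix+(T+L_i)v\big).
\]
All pulses on this interval will have phases $py_i+\nu\theta_i$. We call them pulses $(p,\nu)$ in direction $i$. Their time is
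\[
t_{p,\nu}=\frac{pQ_it_i+\nu(T+L_i)}{pQ_i+\nu K_i},
\]
which is also the time at which a packet with this phase contributes to the density. The lens itself consists of pulses $(0,\nu)$.

Expand \eqref{eq:profile} by Duhamel's formula. Each lens pulse gains a factor $\eta^{1/2}$, and each auxiliary pulse will gain $T^{-1/5}$. Finitely many terms therefore suffice. They are packets of the form \eqref{eq:descend}, in which the phases $y_i$ and $\theta_i$ are used.

The $i$th coordinate of the $v$-frequency of such a packet in $f$ is, up to sign,
\[
T(\tau k^i-n^i)-p_iQ_it_i+O(L^2).
\]
Unless that coordinate is trivial, its modulus is at least $t_*/4$ outside the set
\[
\{|t-t_i|\le t_*/4\}\cup TI_i .
\]
For $n^i\ne0$ this follows from Lemma~\ref{lem:arith}. For $n^i=0$ it follows from $|l^i|\le Q_i^{1/2}$. The three sets are disjoint. Hence a packet contributes to a nonzero mode of the density only if two of its coordinates are trivial. In particular the data at the nonzero modes \eqref{eq:l} do not contribute, and the three directions can be treated one after another.

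\emph{Step 1: the amplifiers.} Let $A=T^{-1/4}$. For $i=1,2,3$ in turn, we add to the profile at time $t_*/2$ a term $a(v)e^{iy_i}+\text{c.c.}$ It is Gaussian transversally to $b_i$, and its marginal is $A\chi(b_i\cdot v/V)$. We prescribe the pulse $(1,0)$ which its free density generates through the linearised Poisson equation. The residual $\rho_F-\mc P(U^a)$ near $t_i$ consists of the modes $(p,0)$. We cancel it by adding data with these phases and with the opposite free density.

The first correction accounts for the linear response of $\la g\ra$, and changes the marginal by $O(AQ_i^{-2})$. Each later correction is $\lesssim A$ times the previous one. Thus the residual falls below $T^{-N-1}$ in $O(N)$ steps. We cut off all these amplitudes at $v$-frequency $M$, at a negligible cost.

At the beginning of $TI_i$, the packet $(1,0)$ in direction $i$ has a marginal $\bar a$ with
\begin{equation}\label{eq:amp}
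|\bar a-A|\le A/2\qquad\text{for }|b_i\cdot v|\le V ,
\end{equation}
since the intervening pulses change it by a relative amount $o(1)$. The packets $(p,0)$ with $|p|\ge2$ are $\lesssim A^2$.

\emph{Step 2: chains of echoes.} This step is inspired by the echo chains of \cite{MV,Bedrossian}. Fix $i$. On $TI_i$ the residual is a sum of terms $(p,\nu)$, with $p\ge0$ and $\nu\ge1$, concentrated near the times $t_{p,\nu}$, together with their conjugates. At first it is due to the lens alone, and is $\lesssim1/T$.

Suppose that it is $\lesssim\delta'$. To cancel its term $(p,\nu)$, we add a pulse $(p+1,\nu)$ with amplitude $\alpha/T$. This pulse ends well before $t_{p,\nu}$. Acting on the packet $(-1,0)$, it creates a packet $(p,\nu)$ whose marginal is, to leading order,
\[
-i\,Q_i|b_i|\,T^{-1}(t_{p+1,\nu}-t_i)\,\alpha\,\bar a^* .
\]
Here $Q_it_{p+1,\nu}/T$ is comparable to $\nu/(p+1)$. By \eqref{eq:amp} we can choose $\alpha\lesssim\delta'/A$ so that the free density of this packet cancels the given term.

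The packet $(p+2,\nu)$, which is created at the same time, is already past its time. The Poisson term of the new pulse and the response of the zero mode are $\lesssim\delta'/(AT)$. Its interactions with the other packets $(p,0)$ and with the other auxiliary pulses are $\lesssim\delta'A$. The lens acts last, when only the packets $(0,\nu)$ contribute, and it changes these by a relative amount $\lesssim1/T$. So the new residual is $\lesssim\delta'T^{-1/4}$, and $O(N)$ steps suffice.

It remains to check that the marginals to be cancelled are concentrated where \eqref{eq:amp} holds. Suppose that each time derivative of the pulses already placed in $TI_i$ costs a factor $\Omega\ge1/\eta$. Commuting with $\mc D$, we see that the nonzero harmonics of their completed flow are concentrated on $|b_i\cdot v|\le\Omega$. So are all packets with $\nu\ne0$. Near $t_{p,\nu}$ the density involves only those packets, the zero mode, and the pulses acting at that time. Commuting with $\mc D$ again, each time derivative of the residual costs at most $\Omega^C$. Hence each step replaces $\Omega$ by a fixed power of $\Omega$, independently of $V$, and we choose $V$ larger than the last of these powers.

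Finally, we note a property that holds at every step. Once the phases $y_i$ and $\theta_i$ are factored out, all $v$-derivatives of the pulse amplitudes are bounded by constant multiples of their sizes. Equivalently, each pulse decays rapidly in $|q||t-t_q|$.

\subsection{Passage through the Last Level}\label{sub:passage}

The potential is now fixed, so what remains is a linear problem. A datum $\phi e^{il\cdot x}$, with $l$ as in \eqref{eq:l}, leaves the interval above as a sum of high packets and one packet $(\bar k,\bar n)$. The latter is given by \eqref{eq:transfer}, with $\vartheta_l$ replaced by $\vartheta_l+\mc R_l$. Here $\mc R_l$ is a differential operator in $v$. It collects the auxiliary pulses and the corrections of order $1/T$ to the lenses. By the last remark, it preserves scales up to $M$ and multiplies sizes by at most $T^{-1/5}$. This remains true after conjugation by $e^{i\bar n^3Lb_3\cdot v}$. The amplifiers and the zero mode produce only high packets and a change of size $T^{-1/5}$ in the zero mode.

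For $\bar n\ne0$ we have $|\vartheta_l|\ge\eta^3/8$ on $|v|\le M$, and a finite Neumann series inverts $\vartheta_l+\mc R_l$. We obtain the following fact.

\medskip
$(\ast)$ \emph{Let $H$ have scale $M^{1/2}$, size $T^{-1/7}$ and no packet with $n=0$. There is a sum of transparent packets, with norm $\|\cdot\|_{s,s}$ at most $T^{-1/10}$, which leaves the interval as $H$, up to high packets and an error of size $T^{-N-C}$.}
\medskip

Apply Proposition~\ref{prop:limit} with
\[
h_J=G^\sharp-\mc M(\pi_1*\dots*\pi_J*\pi'*g).
\]
This is allowed for large $J$, since $h_J\to h$ in the Schwartz space. We add $(\pi')^{-1}d$ to the profile at time $t_*/2$. Let $P_0(x,v)$ be the profile at time $T/R^2$, with the high packets removed. Up to an error of size $T^{-1/5}$, it equals $\pi'*g+d$ for $|v|\le M$ and is planar for $|v|\ge M$.

\subsection{The Remaining Lenses}

For $T/R^2\le t\le t_+$, the function $P(t,x,Tv,v)$ solves \eqref{eq:profile} if
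\begin{equation}\label{eq:twoscale}
\pt_tP+\mathsf E\cdot(T\nabla_w-t\nabla_x+\nabla_v)P=0 .
\end{equation}
Here $\mathsf E$ is obtained from each pulse by writing $q\cdot(x+tv)=\nu\theta+(t-t_q)q\cdot v$. The leading part $T\mathsf E\cdot(\nabla_w-\nabla_x/K)$ of the operator integrates to the lens map. It leaves the Fourier coefficients $(k,k/K)$ unchanged throughout the pulse. The rest of the operator has size $\lambda^C/T$.

Let $\lambda\le\lambda'\le M$, and suppose that at the initial time
\begin{equation}\label{eq:class}
|\pt^\alpha(v\cdot\nabla_x)^jP|\le C_{\alpha j}\,\delta'(\lambda')^{|\alpha|+j}\la v\ra^{-m}.
\end{equation}
By \eqref{eq:slow}, this holds for $P_0$ with $\delta'=\lambda'=\lambda^C$. Differentiating \eqref{eq:twoscale} with $\pt^\alpha\mc D^j$ propagates such bounds, with $\lambda'$ replaced by a fixed power. It also bounds the difference from the leading-order solution, with an extra factor $(\lambda')^C/T$. Now
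\[
\widehat\rho(t,k)=\sum_n\int\widehat P(t,k,n,v)\,e^{i(Tn-tk)\cdot v}dv .
\]
Only the terms with $n=\tau k$ and $|t-\tau T|\le(\lambda')^C$ matter, and time derivatives act on them as $\mc D$. Therefore, up to a negligible error,
\begin{equation}\label{eq:density}
\widehat\rho(t,k)=\sum_{0<\tau\le2}\int(\mc S_JP+\sigma)(k,\tau,v)\,e^{-i(t-\tau T)k\cdot v}dv ,
\end{equation}
where $\sigma$ has scale $(\lambda')^C$ and size $\delta'(\lambda')^C/T$. To define $\sigma$, take the inverse Fourier transform in time of the error term, and multiply by a Gaussian transversally to $k$. The Fourier coefficients of $\mc P(U^a)-1$ have the same representation, with size $\lambda^C/T$.

Define the error to be $\rho-\mc P(U^a)$ minus the nonzero modes of the free density of $G^\sharp$ centred at $2T$. The latter vanish for $t\le t_+$. For $P=P_0$, the error is represented as in \eqref{eq:density} by a signal of size $T^{-1/6}$. This follows from Proposition~\ref{prop:limit} and Lemma~\ref{lem:gram}(iv). We cancel this signal by adding to $P_0$ the function given by Lemma~\ref{lem:gram}(ii). By \eqref{eq:density}, the error is multiplied by at most $T^{-1/2}$. After $O(N)$ repetitions it is below $T^{-N-1}$. The total correction $H$ has size $T^{-1/7}$, and it has scale $M^{1/2}$ by the choice of $M$. We produce it by $(\ast)$.

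\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Let $G^a-G$ be the pull-back, by the planar flow, of everything that was added at time $t_*/2$. That flow has bounded derivatives in the variables of \eqref{eq:profile}, which gives the bound in (e). None of the added modes is parallel to $k_0$, so $\la G^a\ra=\la G\ra$.

The transparent packets have zero density for all $t\le t_*/2$. So do the amplifiers, because a planar field does not change $v$-frequencies transverse to $k_0$, and theirs stay away from zero until $t$ is close to $t_i$. Hence $G^a$ is incoming, and (d) holds for $t\le t_*/2$. Properties (a) and (b) follow from the construction and from commuting with $\mc D$.

We turn to (c). The pulses other than the mirror satisfy $\int t\|\nabla^2U^a\|_\infty dt\le\epsilon_0$, where $\epsilon_0$ is as small as we wish when $M_0$ is large. The pulses of the mirror satisfy $\int\|\nabla^2U^a\|_\infty dt\le C/T$. Along a characteristic they give
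\[
-\int\nabla^2U^a\,dt=T^{-1}\big(\operatorname{diag}(\pt_\theta\beta_i)+o(1)\big).
\]
First omit the planar field, and let $t'\ge0$. Gronwall's lemma gives $|Y(t)|\le C(t-t')|k|$, and then
\begin{equation}\label{eq:jacobi}
\frac{Y(t)}{t-t'}=k+\frac{(t-T)_+(T-t')_+}{T(t-t')}\operatorname{diag}(\pt_\theta\beta_i)k+\big(O(\epsilon_0)+o(1)\big)|k| .
\end{equation}
By \eqref{eq:blaschke}, this proves the lower bound for every $k$. It covers the case $t'\ge t_*/2$.

If $t'<t_*/2$, then the component of $Y$ transverse to $k_0$ is $(t-t')(k^\perp+o(|k|))$ up to time $t_*^2$. In the chosen cone $|k^\perp|\ge c|k|$. At time $t_*/2$ we have $|Y|\le Ct_*|k|$ and $c|k|\le|\dot Y|\le C|k|$. For $t\ge t_*^2$ we may therefore use \eqref{eq:jacobi} with $t'=0$ and with this slope, at the cost of an error $Ct_*|k|$ in $Y$. This proves (c).

It remains to show that the high packets contribute neither to (d) nor to the weak limit. For $t\ge T/R^2$, the density of a high packet is an integral in $v$ with phase $k\cdot x_0$, where $x_0$ is the label of the particle at time $T/R^2$. Since the flow is symplectic, \eqref{eq:jacobi} shows that the gradient of this phase is at least $ct|k|\ge cTK_3/R^4$. By \eqref{eq:twoscale}, each $v$-derivative of the other factors, or of the normalised gradient, costs at most $TR^C$. Repeated integration by parts shows that the integral is negligible, also after multiplication by a test function. This completes (d).

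Finally, by \eqref{eq:twoscale} and Proposition~\ref{prop:limit}, the packets $(k,2k)$ of $P(t_+)$ converge to the Fourier coefficients of $G^\sharp$. The other packets tend weakly to zero. This proves the limit in (e).
\end{proof}

\section{Construction of Exact Solutions}\label{sec:exact}

Gronwall's lemma is of no use for a residual $T^{-N}$ over a time $T$. Instead we remove the residual by changing the data. The change is carried by very fast particles, which are almost unaffected by $U^a$.

\begin{prop}\label{prop:closing}
For each $s$ there is an $N$ with the following property. If (a)--(e) hold and $T$ is large, then there is a Schwartz function $h$ with $\la h\ra=0$ such that $G^a+h$ is incoming with time $t_0+1$. Moreover $\|h\|_{s,s}$ and $\|f^{G^a+h}(t_+)-F(t_+)\|_{0,m}$ tend to zero as $T\to\infty$.
\end{prop}

Only (a)--(e) are used below, so we reuse the letters $\lambda$, $\Omega$ and $R$. The exponents $C$ do not depend on $N$.

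\subsection{Reduction to Low Frequencies}

Let $\mc Y=L^\infty(I;C^{1/2})$ and $\mc W=L^\infty(I;C^{5/2})$, restricted to functions with zero mean in $x$. Let $\rho_W[h]$ be the density of the solution of the linear Vlasov equation with potential $U^a+W$ and profile $h$ at time $t_-$. We must solve
\[
\mc N(h,W):=\rho_W[G^a+h]-\mc P(U^a+W)=0 .
\]
The linearisation at $0$ is $\rho_0[h]+\mc KW-\mc P'W$, where
\begin{equation}\label{eq:K}
\mc KW(t,x)=\int_{t_-}^t\!\int(\nabla W\cdot\nabla_vF)\big(t',X(t'),V(t')\big)\,dv\,dt'
\end{equation}
and $(X,V)$ is the characteristic through $(t,x,v)$. By Schauder's estimates, $\mc P':\mc W\to\mc Y$ has an inverse of norm at most $T^C$.

By (b), the integrand in \eqref{eq:K} is of class $C^{3/2}$. Using also the continuity equation, we get
\[
\|\mc KW\|_{L^\infty C^{3/2}}+\|\pt_t\mc KW\|_{\mc Y}\le T^C\|W\|_{\mc W},\qquad\mc KW(t_-)=0 .
\]
Let $\lambda\gg T$. Let $\Pi$ be a mollifier whose kernel is supported in $t\in[1/\lambda,2/\lambda]$ and has spatial spectrum in $|k|\le\lambda$. We apply it to functions extended by zero for $t<t_-$. For $\xi\in\mc Y$, put
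\begin{equation}\label{eq:reduce}
W_\xi=-(\mc P')^{-1}\xi,\qquad\zeta_\xi=-\Pi\mc KW_\xi .
\end{equation}
Then
\[
\|\zeta_\xi+\mc KW_\xi-\mc P'W_\xi-\xi\|_{\mc Y}\le\tfrac18\|\xi\|_{\mc Y}.
\]
It remains to produce the smooth density $\zeta_\xi$ by a change of the data. Fast particles cannot do this directly, because a particle that resonates with a mode parallel to some $b$ also feels the field in that direction. We use their response to a weak auxiliary wave instead.

\subsection{Fast Beams}

Let $k_1=(1,\lambda^{10},\lambda^{20})$ and $\Omega=\lambda^{30}$. The auxiliary wave is
\[
W_1=2\chi_1\big(\lambda(t-t_-)\big)\cos(k_1\cdot x),
\]
where $\chi_1$ is smooth, vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. Write $\dot\rho[h]=\pt_\e\rho_{\e W_1}[h]|_{\e=0}$. We say that $\xi(t,x)$ is \emph{tuned to $k$}, with size $\delta'$, if it extends smoothly by zero to $t\le t_-$ and
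\[
\|\xi\|_{C^r_{t,x}}\le C_r\delta'\Omega^r,\qquad\|e^{-ik\cdot x}\xi\|_{L^\infty_tC^r_x}\le C_r\delta'\lambda^r\qquad\text{for all }r .
\]

\begin{lem}\label{lem:pump}
$(\mc K-\mc P')W_1$ is a sum of two functions tuned to $\pm k_1$, with size $\Omega^C$.
\end{lem}

\begin{proof}
Only $\mc K$ needs attention. The first bound follows from (b), by commuting the linearised equation with $\pt_t$ and $\pt_x$. For the second, insert $e^{ik_1\cdot x}$ in \eqref{eq:K} and factor it out. The phase is then $k_1\cdot(X(t')-x)$. It is $|k_1|(t-t')$ times a function whose derivatives are bounded by powers of $T$. Since the flow is symplectic, (c) shows that the $v$-gradient of this function is bounded below. Each $x$-derivative costs at most $T^C\la|k_1|(t-t')\ra$, and an integration by parts in $v$ removes the second factor.
\end{proof}

Let $|l-jk_1|\le\lambda^2$, with $j\in\{\pm1,\pm2\}$. No integer vector $k'$ with $0<|k'|\le\lambda^2$ is parallel to $l$, because $|k'\times k_1|\ge\lambda^{10}/2$. So there is an integer vector $\omega\perp l$, with $|\omega|\le\Omega^C$, which is orthogonal to none of these $k'$.

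For $R\gg\Omega$ put $v_*=R\omega$. Let $\xi(t)$ be tuned to $0$ with size $1$, and extend it linearly and smoothly beyond $t_+$, with compact support. The associated \emph{beam} is
\[
h=e^{il\cdot x}\phi(v-v_*),
\]
where $\phi$ is Gaussian transversally to $l$ and the free density of $h$ is $\xi(t)e^{il\cdot x}$. In particular this free density vanishes for $t\le t_-$.

\begin{lem}\label{lem:beam}
For such a beam:
\begin{enumerate}[(i)]
\item $\rho_0[h]-\xi e^{il\cdot x}$ is tuned to $l$, with size $\Omega^CR^{-1/2}$;
\item $\dot\rho[h]$ is a sum of two functions tuned to $l\pm k_1$, with size $\Omega^C$;
\item if $l=k-k_1$ with $|k|\le\lambda^2$, then for $0<|k'|\le\lambda^2$
\[
\widehat{\dot\rho[h]}(t,k')=(k'\cdot v_*)^{-2}\Big(\mathbf 1_{k'=k}\,(k\cdot k_1)\,\chi_1\xi+O(\Omega^CR^{-1/2})\Big)
\]
when $k\ne0$. When $k=0$ these coefficients are $O(\Omega^CR^{-1/2})$.
\end{enumerate}
\end{lem}

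\begin{proof}
Up to a negligible tail, the particles of the beam satisfy $|b\cdot V|\ge R/2$ for every direction $b$ in (a). One integration by parts in time shows that each part of the field changes their velocity by at most $T^C/R$. By (b) and interpolation, their flow differs from free transport by at most $C_rT^{C(r+1)}R^{-1/2}$ in $C^r$. Since $R\gg\Omega$, multiplying this difference by $l$ or by $k_1$ leaves it small. This gives the bounds on $x$-derivatives in (i) and, by Duhamel's formula, in (ii).

Let $f_\e$ be the solution with potential $U^a+\e W_1$, for $|\e|\le\Omega^{-C}$. Since $l\cdot v_*=0$, commuting with $\mc D$ shows that its derivatives in $t$, $x$, $v$ and $\e$ are bounded independently of $R$. Each time derivative costs at most $\Omega$. Interpolation completes (i) and (ii).

If $k\ne0$, then $|k_1\cdot v_*|=|k\cdot v_*|\ge R$, so the wave $W_1$ is averaged out as well. Interpolating also in $\e$, we find that the $\e$-derivatives at $0$ of $\rho=\int f_\e\,dv$ and of $\mathbb P=\int(v-v_*)^{\otimes2}f_\e\,dv$ are $O(\Omega^CR^{-1/2})$ in $C^{10}_{t,x}$. The first two moment equations give
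\[
(\pt_t+v_*\cdot\nabla)^2\rho=\nabla^2:\mathbb P+\nabla\cdot\big(\rho\nabla(U^a+\e W_1)\big).
\]
Differentiating in $\e$ and taking a Fourier coefficient, we obtain
\[
(\pt_t+ik'\cdot v_*)^2\,\widehat{\dot\rho}(k')=-\mathbf 1_{k'=k}(k\cdot k_1)\chi_1\xi+O(\Omega^CR^{-1/2}).
\]
Here $|k'\cdot v_*|\ge R$, whereas the time derivatives are bounded by $\Omega^C$. Solving for the undifferentiated term, and substituting the result in itself, gives (iii).

If $k=0$, compare $f_\e$ instead with the solution for the potential $\e W_1$ alone. That solution has only modes in $\ZZ k_1$, and the same interpolation applies to the difference.
\end{proof}

Suppose that $\xi$ is tuned to $jk_1$, with size $1$. Take one beam for each of its modes with $|l-jk_1|\le\lambda^2$. By Lemma~\ref{lem:beam}(i), the remaining error is again tuned to $jk_1$, with size $R^{-1/4}$. Iterating, we obtain for each $N'$ a linear map $\mc B_R$ into Schwartz functions such that
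\begin{equation}\label{eq:B}
\|\rho_0[\mc B_R\xi]-\xi\|_{L^\infty C^1}\le T^{-N'},\qquad\|\mc B_R\xi\|_{s,s}\le R^{Cs}.
\end{equation}
The last exponent does not depend on $N'$. For $j=-1$, Lemma~\ref{lem:beam} also shows that $\dot\rho[\mc B_R\xi]$ is a function tuned to $-2k_1$, plus an error $O(R^{-1/4})$ in $\mc Y$.

\begin{proof}[Proof of Proposition~\ref{prop:closing}]
Choose $\Omega\ll R\ll R'\ll1/\e$, with exponents depending on $s$. Then choose $N$ and $N'$ so large that $T^{-N}$ and $T^{-N'}$ are less than $\e^3$. In this proof the powers $T^C$ may include powers of $R'$, but not of $\e$.

By Lemma~\ref{lem:pump} and \eqref{eq:B}, there is a real sum of beams $h_1$, with $\|h_1\|_{s,s}\le T^C$, such that $\rho_0[h_1]+(\mc K-\mc P')W_1=O(\e)$. Hence
\begin{equation}\label{eq:res}
\|\mc N(\e h_1,\e W_1)\|_{\mc Y}\le\e^2T^C .
\end{equation}
Let $\mc L$ be the linearisation of $\mc N$ at this point. We construct an approximate right inverse of $\mc L$.

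Let $\|\xi\|_{\mc Y}=1$, and write $\zeta_\xi=\sum_{0<|k|\le\lambda}\zeta_k(t)e^{ik\cdot x}$. Note that $\chi_1=1$ on its support. Let $\mathsf b$ be the sum of the beams with parameter $R$, modes $k-k_1$ and amplitudes
\[
(k\cdot v_*)^2(k\cdot k_1)^{-1}\zeta_k(t).
\]
These are well defined, since $k\cdot k_1\ne0$. Put $\mathsf b'=\mc B_{R'}\rho_0[\mathsf b]$, so that $\rho_0[\mathsf b-\mathsf b']=O(\e^2)$. By Lemma~\ref{lem:beam},
\[
\dot\rho[\mathsf b-\mathsf b']=\zeta_\xi+\zeta'+o(1)\qquad\text{in }L^\infty C^{1/2},
\]
where $\zeta'$ is tuned to $-2k_1$. Set
\[
h_\xi=\operatorname{Re}\big(\e^{-1}(\mathsf b-\mathsf b')-\mc B_{R'}\zeta'\big).
\]
Taylor's formula in $\e$ gives $\rho_{\e W_1}[h_\xi]=\zeta_\xi+o(1)$. The $W$-derivative of $\mc N$ at the new point differs from that at $0$ by at most $\e T^C$. Thus, with $W_\xi$ as in \eqref{eq:reduce}, the linear map $\xi\mapsto(h_\xi,W_\xi)$ satisfies
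\begin{equation}\label{eq:inverse}
\|\mc L(h_\xi,W_\xi)-\xi\|_{\mc Y}\le\tfrac14\|\xi\|_{\mc Y},\qquad\e\|h_\xi\|_{s,s}+\|W_\xi\|_{\mc W}\le T^C\|\xi\|_{\mc Y}.
\end{equation}

Let $\mc Q(h,W)$ be the remainder in the linearisation of $\mc N$ at $(\e h_1,\e W_1)$. On the set where $\|h\|_{s,s}\le a$ and $\|W\|_{\mc W}\le a'$, with $a'\le a\le T^{-C}$, we have
\begin{equation}\label{eq:Q}
\|\mc Q(h,W)-\mc Q(h',W')\|_{\mc Y}\le T^C\big(a'\|h-h'\|_{s,s}+a\|W-W'\|_{\mc W}\big).
\end{equation}
Indeed, $\mc N$ is affine in $h$. By (b), such perturbations change the solution by at most $T^Ca$ in weighted $C^{3/2}$, and the linearised solution is bounded in the same space. The difference of two remainders solves a transport equation. Its source is a sum of products of a field increment and the $v$-gradient of an increment of the solution, and so is controlled in weighted $C^{1/2}$. The term $\mc P$ is smooth on $\mc W$.

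Consider the map
\[
\xi\mapsto\xi-\mc N(\e h_1+h_\xi,\;\e W_1+W_\xi)
\]
on the ball of $\mc Y$ whose radius is twice the bound in \eqref{eq:res}. There we can take $a=\e T^C$ and $a'=\e^2T^C$. By \eqref{eq:inverse} and \eqref{eq:Q}, the Lipschitz constant of the map is at most $\frac14+\e T^C\le\frac12$. So it has a fixed point $\xi$.

The function $h=\e h_1+h_\xi$ is a finite sum of beams, and $\|h\|_{s,s}\le\e T^C$. Hence $G^a+h$ is an incoming profile with the same average as $G^a$. We have constructed a solution of \eqref{eq:V}--\eqref{eq:P} on $I$ with bounded density, which by uniqueness is $f^{G^a+h}$. By (b), it differs from $F$ by at most $\e T^C$ in $\|\cdot\|_{0,m}$.
\end{proof}

\subsection{Proof of the Main Results}

We use the following consequence of the well-posedness theory. Let probability densities $f_0^J\le C\la v\ra^{-m}$, with $m\ge10$, converge weakly to $f_0$. Then at each fixed positive time the solutions converge weakly, and the fields converge in $L^2$. Indeed, propagation of a velocity moment of order larger than $6$ bounds the densities on bounded time intervals, uniformly in $J$. The $W_2$ stability estimates for bounded densities then apply. See \cite[Sections 3--6]{GPI} for VPME, and \cite{Pallard,Loeper} for VP.

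\begin{proof}[Proof of Proposition~\ref{prop:refocus}]
Apply Propositions~\ref{prop:limit}, \ref{prop:approx} and~\ref{prop:closing}, with $\delta$ replaced by a small multiple of itself, and let $G_J=G^a+h$. By (a), the functions $f^{G_J}(t_+)$ are bounded by $C\la v\ra^{-m}$, uniformly in $J$. They converge weakly to $f^{G^\sharp}(-t_0^\sharp)$. The continuity property above gives the convergence at all later times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the sets $\mc G_j$ of Proposition~\ref{prop:cycle}. We prove the following claim by descending induction on $j$. For each incoming $G\in\mc G_j$ with time $t_0$, and for all $s'$ and $\delta$, there is a good incoming profile $G'$ with time $t_0+1$ such that
\[
\la G'\ra=\la G\ra,\qquad\|G'-G\|_{s',s'}\le\delta .
\]
For $j=0$ this is property (iv).

Let $j<0$, and apply Proposition~\ref{prop:refocus} to $G$. By (iii), we have $\mc M(\pi*g)\in\mc G_{j+1}$ if $\delta$ is small. By (ii) and the induction hypothesis, there is a good incoming profile $G^\sharp=\mc M(\pi*g)+h$ with $h\in\mc V$ and $\la h\ra=0$. The inequalities \eqref{eq:large} are strict, so $G_J$ is good for large $J$. This proves the claim.

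Apply the claim to the profile in (i), and let $f_0=f^{G'}(-t_0-1)$. If $s'\ge\max(s,m)$ and $\delta$ is small, then $\|f_0-\mu\|_{s,m}<\e$. The solution with datum $f_0$ satisfies \eqref{eq:large} at a positive time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
Necessity is Theorem~\ref{thm:main}. For sufficiency we recall Gardner's argument \cite{Gardner,MP}, which also applies to VPME. Let $\|f_0^n-\mu\|_{0,m}\to0$, and let $t_n\ge0$ be arbitrary.

The potential energy is $\frac12\int|\nabla U|^2$, with $\int Ue^U$ added for VPME. It is nonnegative, since $\int e^U=1$ in that case, and its initial value tends to zero. Conservation of energy and momentum gives
\[
\limsup_n\int|v-v_0|^2f^n(t_n)\le\int|v-v_0|^2\mu .
\]
Let $\nu$ be a weak limit point of $f^n(t_n)$. The flow preserves volume, so $\int_{|v-v_0|<r}\nu\le\int_{|v-v_0|<r}\mu$ for every $r$. The bound on the second moment forces equality for every $r$. Hence $\int\nu\mu=\int\mu^2$. Since $\|f^n(t_n)\|_{L^2}\to\|\mu\|_{L^2}$, we conclude that $f^n(t_n)\to\mu$ in $L^2$, and by tightness in $L^1$.
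\end{proof}

\end{document}
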